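\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cat}{\mathrm{CAT}}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{A Tits alternative for CAT(0) groups without 3-flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ act properly and cocompactly on a $\cat(0)$ space containing no $3$-dimensional flat. We prove that every subgroup of $\Gamma$ is virtually abelian or contains a non-abelian free group. The space may have any dimension, and need not be polyhedral, smooth or geodesically complete. The free subgroups are found by playing ping-pong near independent limit points of a random walk.
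\end{abstract}

\maketitle

\section{Introduction}

Tits proved in \cite{Ti} that a finitely generated linear group with no free subgroup of rank two is virtually solvable. Whether $\cat(0)$ groups obey a similar dichotomy is one of the standard open questions on non-positive curvature \cite{Be}. Let $\Gamma$ act \emph{geometrically}, that is, properly, cocompactly and by isometries, on a proper $\cat(0)$ space $X$. The question is whether \emph{every subgroup} of $\Gamma$ is virtually abelian or contains a non-abelian free group.

If $X$ contains no flat plane, then $\Gamma$ is hyperbolic and the answer is positive. Once planes are allowed, the known results rely on additional structure, such as isolated flats \cite{HK} or a cubulation \cite{SW}. Osajda and Przytycki \cite{OP} treated $2$-dimensional complexes; they do not need cocompactness, but they use the triangulation in an essential way. Xie \cite{Xi} studied real analytic $4$-manifolds. Le Bars, L\'ecureux and Schillewaert \cite{LLS} used random walks to treat possibly non-discrete buildings of type $\tilde A_2$.

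Another line of work finds a free subgroup in $\Gamma$ itself. This was done for closed manifolds in \cite{BE}, for $2$-dimensional polyhedra in \cite{BBr}, and by Stadler \cite{St2} for geodesically complete spaces without $3$-flats. These results come from rank rigidity, which says nothing about a subgroup containing no rank one isometry. For arbitrary subgroups, even the existence of an element of infinite order was established only recently, by Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW}.

Our first theorem settles the question for all spaces whose flats have dimension at most two.

\begin{thmi}\label{thm:tits}
Let $\Gamma$ act geometrically on a proper $\cat(0)$ space which contains no isometric copy of $\R^3$. Then every subgroup of $\Gamma$ is virtually cyclic, is virtually $\Z^2$, or contains a non-abelian free group.
\end{thmi}

Finite groups count as virtually cyclic. To our knowledge, both of the following special cases are new.

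\begin{cori}\label{cor}
The conclusion of Theorem \ref{thm:tits} holds when $\Gamma$ is
\begin{enumerate}[label=(\roman*)]
\item a group acting geometrically on a $2$-dimensional proper $\cat(0)$ space, not assumed to be a complex;
\item the fundamental group of a closed non-positively curved Riemannian manifold, of any dimension, whose universal cover has no $3$-flat.
\end{enumerate}
\end{cori}

Our strategy is that of \cite{LLS}. Independent limit points of a random walk are opposite, local opposition produces hyperbolic elements, and opposite points serve as the poles of a ping-pong. In a building, the last step works because opposition of chambers is an open condition. A general $\cat(0)$ space has no chambers, and most of this paper is devoted to finding a substitute.

Let $G\le\Gamma$ be finitely generated and non-amenable, and let $\mu$ be a symmetric probability measure whose support is a finite generating set of $G$. The $\mu$-random walk converges to a point of $\bd X$. We write $\nu$ for the law of this point, $\Lambda$ for the support of $\nu$, and $\angle$ for the angular metric on $\bd X$.

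\begin{Def}
Let $M\subseteq\bd X$ be closed and $G$-invariant, and let $0<s<\pi/2$ be such that every point of $\Lambda$ is at angular distance at most $s$ from some point of $M$. The pair $(M,s)$ is a \emph{gap} if there are $\xi,\eta\in\Lambda$ for which no $\zeta\in M$ satisfies
\begin{equation}\label{eq:between}
\angle(\xi,\zeta)\le s\quad\text{and}\quad\angle(\zeta,\eta)\le\pi-s .
\end{equation}
\end{Def}

Theorem \ref{thm:tits} will follow from the next two results. The first makes no assumption on the flats of $X$.

\begin{thmi}\label{thm:pingpong}
If there is a gap, then $G$ contains a non-abelian free group.
\end{thmi}

\begin{thmi}\label{thm:gap}
If $X$ has no $3$-flat and $G$ fixes no point of $\bd X$, then there is a gap.
\end{thmi}

The proof of Theorem \ref{thm:gap} depends on the circumradius of $\Lambda$. When it is less than $\pi$, we argue in the Tits boundary, in the spirit of \cite{BBu,GS,Ri}. When it equals $\pi$, we pick a hyperbolic element and rescale the space along its axis, in the direction of the axis only. This turns the absence of a gap into four linear inequalities, from which we derive a contradiction.

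\begin{rem}
We do not settle the question for spaces with $3$-flats. Theorem \ref{thm:pingpong} remains valid there, but both cases of Theorem \ref{thm:gap} use that the Tits boundary has dimension at most one. Note also that the theorems of \cite{OP,LLS} allow actions which are not geometric, so they are not special cases of ours.
\end{rem}

\section{CAT(0) spaces}

Throughout the paper, $X$ is a proper $\cat(0)$ space with a geometric action of $\Gamma$, and $o\in X$ is a base point. We refer to \cite{BH} for background.

\subsection{Angles at infinity}
Convergence in $\overline X=X\cup\bd X$, and closedness of subsets, always refer to the cone topology, which is compact and metrizable. The angular metric is $\angle=\sup_x\angle_x$. The associated length space $\bd_TX$ is $\cat(1)$, and its metric agrees with $\angle$ at distances less than $\pi$. Two points are \emph{opposite} if their angular distance is $\pi$. Busemann functions are normalized by $b_\xi(o)=0$. We use the following standard facts, for which see \cite[II.2, II.3, II.8, II.9]{BH}.

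\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} For fixed $x$, the function $\angle_x$ is continuous on $(\overline X\setminus\{x\})^2$. It is upper semicontinuous when $x$ varies as well. The metric $\angle$ is lower semicontinuous.
\item\label{A2} Let $\rho$ be a ray ending at $\eta$. Then $\angle_{\rho(u)}(\xi,\eta)$ is non-decreasing in $u$, with limit $\angle(\xi,\eta)$. The convex function $b_\xi\circ\rho$ has right derivative $-\cos\angle_{\rho(u)}(\xi,\eta)$. In particular,
\[b_\xi(\rho(u))\le b_\xi(\rho(0))-u\cos\angle(\xi,\eta).\]
\item\label{A3} If $\rho,\rho'$ are rays with a common origin, ending at $\eta,\eta'$, then $d(\rho(u),\rho'(u))/u$ is non-decreasing, with limit $2\sin(\angle(\eta,\eta')/2)$.
\item\label{A4} If $\rho$ is the ray from $x$ to $\eta$ and $d(x,y)=u$, then
\[d(y,\rho(u))^2\le 2u\big(u+b_\eta(y)-b_\eta(x)\big).\]
This is the $\cat(0)$ inequality for the triangle $x,y,\rho(T)$ as $T\to\infty$.
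\item\label{A5} Let $N$ be closed and convex, with projection $\pr$, and let $x\notin N$. Along the geodesic from $x$ to $y\in\overline X$, the convex function $d(\cdot,N)$ has initial derivative $-\cos\angle_x(\pr x,y)$.
\end{enumerate}

The next lemma is a form of $\pi$-convergence \cite{PS}. It replaces the North--South dynamics of strongly regular elements.

\begin{lem}\label{lem:pi}
Suppose that $g_no\to\xi$ and $g_n^{-1}o\to\eta$, where $\xi,\eta\in\bd X$. If $\zeta_n\to\zeta$ and $g_n\zeta_n\to\zeta'$ in $\bd X$, then $\angle(\zeta,\eta)+\angle(\zeta',\xi)\le\pi$.
\end{lem}

\begin{proof}
Let $x,y\in X$. In the triangle with vertices $x$, $g_n^{-1}y$ and $\zeta_n$, the two finite angles add up to at most $\pi$. Thus $\angle_x(g_n^{-1}y,\zeta_n)+\angle_y(g_nx,g_n\zeta_n)\le\pi$. Let $n\to\infty$, then take the supremum over $x$ and $y$.
\end{proof}

\subsection{One-dimensional Tits boundaries}
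Let $\xi,\eta$ be opposite, and suppose that $\zeta$ satisfies \eqref{eq:between} for some $s\in(0,\pi)$. Then both inequalities are equalities, and $\zeta$ lies on a unique Tits geodesic of length $\pi$ from $\xi$ to $\eta$. We call such a geodesic a \emph{meridian} from $\xi$ to $\eta$, and we call $s$ the \emph{height} of $\zeta$.

If $X$ has no $3$-flat, then $\bd_TX$ has dimension at most one \cite[Theorem C]{Kl}, so it is locally an $\R$-tree. Hence two geodesics with a common origin and no common initial segment form a local geodesic. Recall that in a $\cat(1)$ space, a local geodesic of length at most $\pi$ is a geodesic.

\begin{lem}\label{lem:meridians}
Assume that $X$ has no $3$-flat. If $\zeta,\zeta'$ lie at heights $s,s'$ on distinct meridians from $\xi$ to $\eta$, then $\angle(\zeta,\zeta')=\pi-|\pi-s-s'|$.
\end{lem}

\begin{proof}
The two meridians meet only at their ends, so they form a closed local geodesic of length $2\pi$. Its shorter arc between $\zeta$ and $\zeta'$ is a geodesic of the stated length.
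\end{proof}

\subsection{Axes and parallel sets}\label{sec:axes}
Let $S\subset\Gamma$ be finite and $R\geq0$. The centralizer of $S$ acts cocompactly on the closed convex set
\[C(S,R)=\{x\in X\mid d(x,gx)\le R\text{ for all }g\in S\}.\]
Indeed, write the points of this set as $\gamma k$, with $\gamma\in\Gamma$ and $k$ in a fixed compact set. By properness the tuple $(\gamma^{-1}g\gamma)_{g\in S}$ takes finitely many values, and two elements $\gamma$ giving the same value differ by an element of the centralizer.

An element $a\in\Gamma$ of infinite order is hyperbolic. Let $|a|$ be its translation length, $c$ an axis with $ac(t)=c(t+|a|)$, and $a^\pm=c(\pm\infty)$. The union of the lines parallel to $c$ is a closed convex set $P=\R\times Y$, in which $c(t)=(t,q_0)$. The element $a$ acts on $P$ by $(t,q)\mapsto(t+|a|,\bar aq)$, where $\bar aq_0=q_0$. The union of its axes is $\Min(a)=\R\times Y_0$, where $Y_0$ is the fixed set of $\bar a$. The centralizer of $a$ preserves $P$ and acts cocompactly on $\Min(a)$. It need not act cocompactly on $P$, since $\bar a$ may have infinite order.

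We identify $\bd Y$ with the set of midpoints of the meridians from $a^-$ to $a^+$ contained in $\bd P$. If $X$ has no $3$-flat, then distinct points of $\bd Y$ are opposite, by Lemma \ref{lem:meridians}.

\begin{lem}\label{lem:long}
For all $K,\varepsilon>0$ there is $L$ with the following property. If a geodesic segment of length at least $2L$ lies in the $K$-neighborhood of an axis of $a$, then its midpoint is within $\varepsilon$ of $P$.
\end{lem}

\begin{proof}
Take counterexamples of length tending to infinity, and use the centralizer to keep their midpoints bounded. They subconverge to a line at bounded distance from an axis. This line lies in $P$, a contradiction.
\end{proof}

\section{Stationary measures}

In this section and the next, $G$, $\mu$, $\nu$ and $\Lambda$ are as in the introduction.

\subsection{Generalities}
Let $(g_k)_{k\in\Z}$ be independent with law $\mu$, and put $Z_n=g_1\cdots g_n$. By Kesten's theorem there is $\varrho<1$ with $\mathbb P(Z_n=g)\le\varrho^n$ for all $g$. The number of $g\in\Gamma$ with $d(o,go)\le R$ is at most exponential in $R$. Therefore the drift $\ell=\lim d(o,Z_no)/n$ is positive, and the following theorem applies.

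\begin{thm}[Karlsson--Margulis \cite{KM}]\label{thm:KM}
If $\ell>0$, then almost surely there is a ray $\rho$ from $o$ such that $d(Z_no,\rho(n\ell))/n\to0$.
\end{thm}

In particular $\xi^+=\lim Z_no$ exists. Its law $\nu$ is $\mu$-stationary, so $\Lambda$ is $G$-invariant. As $\mu$ is symmetric, $\xi^-=\lim g_0^{-1}g_{-1}^{-1}\cdots g_{-n}^{-1}o$ has the same law, and it is independent of $\xi^+$.

\subsection{Opposite points}
The next proposition collects standard consequences. Its first part is the analogue of the opposition theorem used in \cite{LLS}.

\begin{prop}\label{prop:rw}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\nu\otimes\nu$-almost every pair is opposite.
\item Every $G$-invariant Borel subset of $\Lambda^2$ has measure $0$ or $1$.
\item For all $\xi,\eta\in\Lambda$ there are $h_n\in G$ with $h_no\to\xi$ and $h_n^{-1}o\to\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
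(i) Let $(Z_n')$ be an independent copy of $(Z_n)$. Since $Z_n'^{-1}Z_n$ has the law of $Z_{2n}$, we have $d(Z_no,Z_n'o)/n\to2\ell$ in probability. Apply Theorem \ref{thm:KM} and \ref{A3}.

(ii) The shift of the sequence $(g_k)$ is ergodic, and it sends $(\xi^-,\xi^+)$ to $(g_1^{-1}\xi^-,g_1^{-1}\xi^+)$.

(iii) Write $Z_{2n}=Z_nV_n$. In a metric on $\overline X$, the distance from $Z_{2n}o$ to $Z_no$ tends to $0$ in probability. Reading the increments backwards, so does the distance from $Z_{2n}^{-1}o$ to $V_n^{-1}o$. Since $Z_n$ and $V_n$ are independent, $(Z_{2n}o,Z_{2n}^{-1}o)$ converges in law to $\nu\otimes\nu$, whose support is $\Lambda^2$.
\end{proof}

The function $D(\zeta)=\sup_{\eta\in\Lambda}\angle(\zeta,\eta)$ on $\bd X$ is $G$-invariant and lower semicontinuous. Let $r$ be its minimum, the \emph{circumradius} of $\Lambda$. The set $M_0=\{D=r\}$ is non-empty, closed and $G$-invariant. By Proposition \ref{prop:rw}(i) we have $r\geq\pi/2$.

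\begin{prop}\label{prop:radius}
For every $\zeta\in\bd X$, we have $\angle(\zeta,\eta)\geq r$ for $\nu$-almost every $\eta$. Every point of $\Lambda$ is at angular distance at most $\pi-r$ from some point of $M_0$.
\end{prop}

\begin{proof}
Fix $t<r$ and put $f(\zeta)=\nu\{\eta\mid\angle(\zeta,\eta)>t\}$. The set being measured is open and meets $\Lambda$, so $f>0$. By Fatou's lemma $f$ is lower semicontinuous, so it has a positive minimum. Now
\[f(Z_n^{-1}\zeta)=\mathbb P\big(\angle(\zeta,\xi^+)>t\mid g_1,\dots,g_n\big),\]
and this martingale converges almost surely to the indicator of the event $\angle(\zeta,\xi^+)>t$. Hence the event has probability one.

For the second claim, let $\xi\in\Lambda$ and $\kappa\in M_0$. Pick $\eta\in\Lambda$ with $\angle(\kappa,\eta)\geq r$, and $h_n$ as in Proposition \ref{prop:rw}(iii). By Lemma \ref{lem:pi}, any limit point of $(h_n\kappa)$ is within $\pi-r$ of $\xi$.
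\end{proof}

\subsection{Proof of Theorem \ref{thm:pingpong}}
Let $(M,s)$ be a gap. The pairs $(\xi,\eta)\in\Lambda^2$ for which no $\zeta\in M$ satisfies \eqref{eq:between} form a non-empty invariant set. It is open, by compactness of $M$ and \ref{A1}, so it has full measure by Proposition \ref{prop:rw}(ii). We can therefore choose $\xi_1,\dots,\xi_4\in\Lambda$ such that $(\xi_i,\xi_j)$ belongs to it whenever $i\ne j$. Put
\[K_i=\{\zeta\in M\mid\angle(\zeta,\xi_i)\le s\},\qquad U_i=\{\zeta\in M\mid\angle(\zeta,\xi_i)>\pi-s\}.\]
The sets $K_i$ are compact and non-empty, the sets $U_i$ are open in $M$, and $K_i\subseteq U_j$ for $i\neq j$. Since $s<\pi/2$, the $K_i$ are pairwise disjoint. Choose pairwise disjoint compact neighborhoods $N_i$ of $K_i$ in $M$, with $N_i\subseteq U_j$ for $i\ne j$.

Take $h_n$ with $h_no\to\xi_1$ and $h_n^{-1}o\to\xi_2$. The set $N_1\cup N_3\cup N_4$ is a compact subset of $U_2$. By Lemma \ref{lem:pi}, its images under $h_n$ accumulate only in $K_1$. The same argument applies to $h_n^{-1}$, so for large $n$ the element $g=h_n$ satisfies
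\[g(N_1\cup N_3\cup N_4)\subseteq N_1,\qquad g^{-1}(N_2\cup N_3\cup N_4)\subseteq N_2.\]
Using $\xi_3,\xi_4$ we get a second element $g'$ in the same way. By the ping-pong lemma, $g$ and $g'$ generate a free group of rank two.\qed

\subsection{Circumradius less than $\pi$}
Suppose that there is no gap. Taking $M=\Lambda$, we obtain:
\begin{equation}\label{star}\tag{$*$}
\text{for all }\xi,\eta\in\Lambda\text{ and }s\in(0,\pi),\text{ some }\zeta\in\Lambda\text{ satisfies \eqref{eq:between}.}
\end{equation}
Here the case $s>\pi/2$ follows by exchanging $\xi$ and $\eta$, and the case $s=\pi/2$ by passing to a limit.

\begin{prop}\label{prop:small}
Assume that $X$ has no $3$-flat, that there is no gap, and that $r<\pi$. Then $G$ fixes a point of $\bd X$.
\end{prop}

\begin{proof}
Put $\beta=\pi-r\in(0,\pi/2]$. Fix $\xi\in\Lambda$ which is opposite to $\nu$-almost every point, and let $\eta\in\Lambda$ be opposite to $\xi$. By \eqref{star} there is $\zeta\in\Lambda$ at height $\pi-\beta$ on a meridian $\sigma$ from $\xi$ to $\eta$. Points of $M_0$ are within $r$ of $\zeta$, so Lemma \ref{lem:meridians} gives:
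\begin{quote}
a point of $M_0$ lying on a meridian from $\xi$ to $\eta$, at a height in $(0,2\beta)$, lies on $\sigma$.
\end{quote}

If $\beta=\pi/2$, then every point of $M_0$ is the midpoint of a meridian from $\xi$ to $\eta$. So $M_0$ is a single point, and $G$ fixes it.

Assume that $\beta<\pi/2$, and fix $0<\varepsilon<\min(\beta,\pi/2-\beta)$. By Proposition \ref{prop:radius} there is $\kappa\in M_0$ with $\angle(\xi,\kappa)\le\beta$. As $(M_0,\beta+\varepsilon)$ is not a gap, there is also $\kappa'\in M_0$ at height $\beta+\varepsilon$ on a meridian from $\xi$ to $\eta$. For every $\eta'\in\Lambda$ opposite to $\xi$ we have $\angle(\kappa,\eta')\le r$, so $\kappa$ lies at height $\beta$ on a meridian $\sigma'$ from $\xi$ to $\eta'$. Taking $\eta'=\eta$, we see that both $\kappa$ and $\kappa'$ lie on $\sigma$.

For general $\eta'$, the meridians $\sigma$ and $\sigma'$ agree up to $\kappa$. Suppose that they separate at height $\beta+u$, with $u<\varepsilon/2$. The path from $\kappa'$ to $\eta'$ through the branch point is a local geodesic of length $r+\varepsilon-2u\in(r,\pi)$. This contradicts $\angle(\kappa',\eta')\le r$. Hence the point $p$ of $\sigma$ at height $\beta+\varepsilon/2$ lies on $\sigma'$, and $\angle(p,\eta')=r-\varepsilon/2$. The points $\eta'$ are dense in $\Lambda$, so $D(p)\le r-\varepsilon/2$ by \ref{A1}. This contradicts the definition of $r$.
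\end{proof}

\section{Hyperbolic elements}

In this section we assume that $X$ has no $3$-flat, that \eqref{star} holds, and that $r=\pi$. We shall reach a contradiction. By Proposition \ref{prop:radius}, \emph{every} point of $\bd X$ is opposite to $\nu$-almost every point.

\subsection{From opposite points to hyperbolic elements}
In \cite{LLS}, an isometry $g$ is shown to be hyperbolic when $gx$ and $g^{-1}x$ lie in opposite sectors at $x$. In a $\cat(0)$ group, approximate opposition is enough. The conclusion of the next lemma is contained in \cite{HIJKW}, and the angle estimate is of the type used in \cite{CM}.

\begin{lem}
The group $G$ contains a hyperbolic element $a$, and $a^\pm\in\Lambda$.
\end{lem}

\begin{proof}
Let $k$ bound the orders of the torsion elements of $\Gamma$. Let $g$ be such an element, let $x$ be a point moved by $g$, and let $p$ be the projection of $x$ to the fixed set of $g$. For $x'\in[p,x]$, the circumcenter of the $\langle g\rangle$-orbit of $x'$ is fixed by $g$, so $d(p,x')\le k\,d(x',gx')$. Letting $x'\to p$ gives $\angle_p(x,gx)\geq1/k$. Hence
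\[\angle_x(gx,g^{-1}x)\le\angle_x(gx,p)+\angle_{gx}(p,x)\le\pi-1/k.\]
Now take opposite points $\xi,\eta\in\Lambda$, and $x$ with $\angle_x(\xi,\eta)>\pi-1/k$. For large $n$, the element $a=h_n$ of Proposition \ref{prop:rw}(iii) violates the inequality above, so it has infinite order.

Some $\eta'\in\Lambda$ is opposite to $a^-$, and $a^n\eta'\to a^+$ by Lemma \ref{lem:pi}. Thus $a^+\in\Lambda$, and likewise $a^-\in\Lambda$.
\end{proof}

We fix $a$, use the notation of Section \ref{sec:axes}, and take $o=c(0)$.

\subsection{Fixed ends of the parallel set}
For $y\in\bd Y$ and $\theta\in(0,\pi/2)$, let $z_\theta(y)$ be the point at height $\theta$ on the meridian from $a^-$ to $a^+$ through $y$. It depends continuously on $y$. The next lemma is close in spirit to Stadler's regular points on periodic Morse flats \cite{St1}.

\begin{lem}\label{lem:regular}
There is $\theta_0\in(0,\pi/2)$ such that, for every $y\in\bd Y$ fixed by $a$, the meridian through $y$ contains a Tits neighborhood of $z_{\theta_0}(y)$.
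\end{lem}

\begin{proof}
Write $N=\Min(a)$, and let $\pr$ be the projection to $N$. The points of $\bd Y$ fixed by $a$ are those of $\bd Y_0$. The sets $A_\theta=z_\theta(\bd Y_0)$ are compact and invariant under the centralizer of $a$. Since $X$ is cocompact and has no $3$-flat, there is $K$ such that $X$ contains no Euclidean cube $[0,K]^3$.

We claim that, for small $\theta$, no ray ending in $A_\theta$ stays at constant distance $K$ from $N$. Suppose that $\rho_j$ are such rays, with $\theta_j\to0$. Let $\rho_j'\subset N$ be the ray from $\pr\rho_j(0)$ asymptotic to $\rho_j$. It stays within $K$ of $\rho_j$, so $\rho_j'=\pr\circ\rho_j$. Its $Y$-component has speed $\sin\theta_j$. Put $u_j=K/\sin\theta_j$. Then $\rho_j([0,3u_j])$ lies within $4K$ of the axis through $\rho_j'(0)$. By Lemma \ref{lem:long} and convexity, $\rho_j([u_j,2u_j])$ is at distance $o(1)$ from a segment of $P$.

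Use the centralizer to keep $\rho_j'(0)$ bounded. The $Y$-components of these segments then subconverge to a segment $[q,q']$ at constant distance $K$ from $Y_0$, whose ends project to points of $Y_0$ at distance $K$ from each other. By \ref{A5}, the quadrilateral formed by $q,q'$ and their projections has four angles at least $\pi/2$. So it bounds a flat square of side $K$ \cite[II.2.11]{BH}. Then $P$ contains a cube of side $K$, a contradiction. This proves the claim. Fix $\theta_0$ for which it holds.

Let $d(x,N)=K$ and $\zeta\in A_{\theta_0}$. Along the ray from $x$ to $\zeta$, the function $d(\cdot,N)$ is convex, bounded and not constant. Its initial derivative is therefore negative, so $\angle_x(\pr x,\zeta)<\pi/2$. The centralizer acts cocompactly on the set of such pairs $(x,\zeta)$. By \ref{A1}, this angle is at most $\pi/2-\varepsilon$ for some uniform $\varepsilon\in(0,\theta_0)$.

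If $\angle(\zeta,\zeta')<\varepsilon$, then $\angle_x(\pr x,\zeta')<\pi/2$ whenever $d(x,N)=K$. By \ref{A5} and convexity, the ray from $o$ to $\zeta'$ never reaches distance $K$ from $N$. Thus $\zeta'\in\bd N$, which is a union of meridians. By Lemma \ref{lem:meridians}, $\zeta'$ lies on the same meridian as $\zeta$.
\end{proof}

Put $\Omega=\{y\in\bd Y\mid z_{\theta_0}(y)\in\Lambda\}$. This set is compact and $a$-invariant.

\begin{lem}\label{lem:nofixed}
The element $a$ fixes no point of $\Omega$.
\end{lem}

\begin{proof}
Suppose that it fixes $y\in\Omega$. Almost every $\eta\in\Lambda$ is opposite to a countable dense subset of the meridian through $y$, and hence to all its points. By \eqref{star} there are points arbitrarily Tits-close to $z_{\theta_0}(y)$ which are not opposite to $\eta$. This contradicts Lemma \ref{lem:regular}.
\end{proof}

\subsection{Rescaling along the axis}
Let $L_i\to\infty$. We study rays and Busemann functions through the maps $(s,q)\mapsto(sL_i,q)$ from $\R\times Y$ to $P$, which send geodesics to geodesics. In this subsection and the next we pass to subsequences freely.

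\begin{lem}\label{lem:rays}
Fix a sign $\pm$. Let $\rho_i$ be rays from $o$ such that $d(\rho_i(sL_i),c(\pm sL_i))$ is bounded for each $s>0$. Then there is a geodesic $\gamma\colon[0,\infty)\to Y$ from $q_0$, of constant and possibly zero speed, such that along a subsequence
\[d\big(\rho_i(sL_i),(\pm sL_i,\gamma(s))\big)\to0\quad\text{for all }s\geq0.\]
\end{lem}

\begin{proof}
Fix $s$. The segments $\rho_i([0,2sL_i])$ stay in a bounded neighborhood of $c$. By Lemma \ref{lem:long}, $\rho_i(sL_i)$ is at distance $o(1)$ from a point $(t_i,q_i)\in P$. As $q_i$ is bounded, Pythagoras' theorem gives $t_i=\pm sL_i+o(1)$. By convexity, $\rho_i([0,sL_i])$ is uniformly $o(1)$-close to the segment of $P$ from $o$ to $(t_i,q_i)$. Extract a limit of $q_i$ for $s=1,2,\dots$ and take a diagonal subsequence.
\end{proof}

We call $\gamma$ the \emph{limit} of the rays $\rho_i$ at scale $L_i$, with the given sign.

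\begin{lem}\label{lem:busemann}
Let $m_i\to y$ in $\bd X$, and assume that $\limsup_i b_{m_i}(c(sL_i))\le|s|$ for all $s\in\R$. Then $y\in\bd Y$, and along a subsequence
\[b_{m_i}(sL_i,q)\to b_y(q)+\phi(s)\]
locally uniformly on $\R\times Y$, where $\phi$ is convex and $|\phi(s)|\le|s|$.
\end{lem}

\begin{proof}
The convex functions $b_{m_i}\circ c$ vanish at $0$ and are bounded above at $\pm L_i$. So they tend to $0$ on compact sets, and $b_y$ vanishes on $c$. The rays from $c$ to $y$ are then perpendicular to $c$, and they sweep out a flat half-plane \cite[II.9.3]{BH}. Hence $y\in\bd Y$.

The functions $b_{m_i}(sL_i,q)$ are convex on $\R\times Y$, $1$-Lipschitz in $q$, and locally uniformly bounded. They subconverge locally uniformly to a convex function $B$, with $B(0,\cdot)=b_y$. Let $\gamma_q$ be the ray from $q$ to $y$ in $Y$. Apply convexity on the segment from $(s,q)$ to $(0,\gamma_{q_0}(T))$, and let $T\to\infty$. This gives $B(s,\gamma_q(u))\le B(s,q)-u$. Therefore
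\[B(s,q')-B(s,q)\le d(q',\gamma_q(u))-u\xrightarrow[u\to\infty]{}b_y(q')-b_y(q).\]
Exchanging $q$ and $q'$ gives equality. We take $\phi(s)=B(s,q_0)$.
\end{proof}

Put $\phi^\pm=\lim_{s\to\pm\infty}\phi(s)/s$, so that $\phi^-\le\phi^+$. For a geodesic $\gamma$ of speed $v$ in $Y$, put $e(y,\gamma)=\lim_{s\to\infty}b_y(\gamma(s))/s$. Since distinct points of $\bd Y$ are opposite,
\begin{equation}\label{eq:e}
e(y,\gamma)=-v\ \text{ if }\gamma\text{ ends at }y,\qquad e(y,\gamma)=v\ \text{ otherwise.}
\end{equation}
Suppose that both lemmas apply, and that the endpoint of $\rho_i$ is within $\pi/2-\alpha_i$ of $m_i$, where $\alpha_i\geq0$ and $L_i\sin\alpha_i\to\tau$. By \ref{A2} we have $b_y(\gamma(s))+\phi(\pm s)\le-\tau s$. Hence
\begin{equation}\label{eq:slope}
e(y,\gamma)\pm\phi^\pm\le-\tau .
\end{equation}

We now construct points of $\Lambda$ whose rays leave the axis slowly.

\begin{lem}\label{lem:slow}
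There are points $\eta_i\in\Lambda\setminus\{a^+\}$, opposite to $a^-$, with the following properties. For $n\geq0$, let $R_i(n)$ be the time at which the ray from $o$ to $a^n\eta_i$ reaches distance $1$ from $c$.
\begin{enumerate}[label=(\roman*)]
\item For each $i$, we have $R_i(n)\to\infty$ as $n\to\infty$.
\item For any $n_i\geq0$, we have $R_i(n_i)\to\infty$. If moreover $L_i\to\infty$ and $L_i/R_i(n_i)\to v\in[0,1]$, then the rays from $o$ to $a^{n_i}\eta_i$ have, along a subsequence, a limit of speed $v$ at scale $L_i$, with sign $+$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{star} there is a point of $\Lambda$ at angular distance $1/i$ from $a^+$. Choose $T_i\geq i$ such that the ray from $o$ to this point is at distance more than $i$ from $c$ at time $T_i$. Points opposite to $a^-$ are dense in $\Lambda$. So we can choose such a point $\eta_i$ close enough that
\[d(\rho_i^0(T_i),c)>i\quad\text{and}\quad\alpha_i(2T_i)<2/i.\]
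Here $\rho_i^t$ is the ray from $c(t)$ to $\eta_i$, and $\alpha_i(t)=\pi-\angle_{c(t)}(a^-,\eta_i)$. By \ref{A2}, $\alpha_i$ is non-decreasing and tends to $0$ at $-\infty$, and
\[b_{\eta_i}(c(t+u))-b_{\eta_i}(c(t))\le-u\cos\alpha_i(t+u).\]
Then \ref{A4} gives
\begin{equation}\label{eq:slow}
d\big(\rho_i^t(u),c(t+u)\big)\le u\,\alpha_i(t+u).
\end{equation}
The ray from $o$ to $a^n\eta_i$ is the image of $\rho_i^{-n|a|}$ under $a^n$. So \eqref{eq:slow} implies (i), and also $R_i(n)\geq i/2$.

Put $t_i=-n_i|a|$ and $\rho_i=\rho_i^{t_i}$. Fix $K\geq1$. Let $S_i$ be the time at which $\rho_i$ reaches distance $K$ from $c$, and let $c(t_i')$ be the projection of $\rho_i(S_i)$ to $c$.

We claim that $t_i'\le T_i+2K$ when $i\geq2K$. We may assume that $t_i'>0$. By convexity, $o$ is within $K$ of $\rho_i(u_i)$ for some $u_i\le S_i$, so $t_i'\le S_i-u_i+2K$. The point $\rho_i^0(S_i-u_i)$ is within $K$ of $\rho_i(S_i)$, hence within $2K$ of $c$. This forces $S_i-u_i<T_i$, which proves the claim.

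For fixed $L$ and large $i$, the claim and \eqref{eq:slow} show that $\rho_i^{t_i'}([0,L])$ lies within $1$ of $c$. Since $\rho_i(S_i+u)$ is within $K$ of $\rho_i^{t_i'}(u)$, the segment $\rho_i([0,S_i+L])$ lies within $K+1$ of $c$. As $S_i\to\infty$, Lemma \ref{lem:long} gives $d(\rho_i(S_i),P)\to0$. So $\rho_i([0,S_i])$ is uniformly $o(1)$-close to a segment of $P$ issuing from $c(t_i)$. By \eqref{eq:slow}, the $\R$-coordinate increases along this segment. Hence, uniformly for $0\le u\le S_i$, both $d(\rho_i(u),c)$ and $d(\rho_i(u),c(t_i+u))$ equal $Ku/S_i+o(1)$.

In particular $S_i/R_i(n_i)\to K$. As $K$ is arbitrary, $d(\rho_i(sL_i),c(t_i+sL_i))\to sv$ for every $s\geq0$. Translate by $a^{n_i}$ and apply Lemma \ref{lem:rays}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
Choose $0<\theta_i<1/i$ with $\theta_iR_i(0)<1/i$. By \eqref{star} there are points $\zeta_i,\zeta_i'\in\Lambda$, at heights $\theta_i$ and $\theta_0$, on meridians from $a^-$ to $\eta_i$. Let $p_i,p_i'$ be the midpoints of these meridians. Applying \eqref{star} to $a\zeta_i$ and $\eta_i$, we get a point $m_i$ with
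\[\angle(m_i,a\zeta_i)\le\pi/2\quad\text{and}\quad\angle(m_i,\eta_i)\le\pi/2 .\]
The next lemma says that, seen from any point of the negative half-axis, $m_i$ looks like either $p_i$ or $ap_i$.

\begin{lem}\label{lem:two}
Let $n_i\geq0$. Suppose that, along a subsequence, $a^{n_i}p_i\to y_0$, $a^{n_i}m_i\to y$ and $\theta_iR_i(n_i)\to\lambda\in[0,\infty]$. Then $y_0\in\Omega$ and $y\in\{y_0,ay_0\}$. Moreover $y=y_0$ if $\lambda=0$, and $y=ay_0$ if $\lambda=\infty$.
\end{lem}

\begin{proof}
Replace $\eta_i,\zeta_i,\zeta_i',p_i,p_i',m_i$ by their images under $a^{n_i}$. This preserves all the relations between them. Write $R_i=R_i(n_i)$.

We first work at scale $R_i$, where the rays from $o$ to $\eta_i$ have a limit of speed $1$. By \ref{A2}, $b_{p_i}$ is non-increasing along these rays, and non-decreasing along $c$. So Lemma \ref{lem:busemann} applies to $p_i$, and the resulting function of $s$ is non-decreasing. By \eqref{eq:slope} and \eqref{eq:e}, the limit ray ends at $y_0$. The same argument applies to $p_i'$, so we may assume that $p_i'\to y_0$. By \ref{A1}, a limit point of $(\zeta_i')$ is within $\theta_0$ of $a^-$ and within $\pi/2-\theta_0$ of $y_0$. It is therefore $z_{\theta_0}(y_0)$, and $y_0\in\Omega$.

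We now work at scale $L_i=\min(R_i,1/\theta_i)$. We have
\[L_i/R_i\to v=\min(1,1/\lambda),\qquad L_i\theta_i\to\tau=\min(1,\lambda),\qquad\max(v,\tau)=1.\]
The rays from $o$ to $\eta_i$ have a limit $\gamma$ of speed $v$, with sign $+$. Since $\angle(a^-,a\zeta_i)=\theta_i$, \ref{A3} and Lemma \ref{lem:rays} show that the rays from $o$ to $a\zeta_i$ have a limit $\gamma'$ of speed at most $\tau$, with sign $-$.

The function $b_{m_i}$ is non-increasing along both families of rays, so Lemma \ref{lem:busemann} applies to $m_i$. It applies to $p_i$ as before. Denote the limits by $b_y+\phi$ and $b_{y_0}+\psi$, where $\psi$ is non-decreasing. Since $|a|/L_i\to0$, the limit for $ap_i$ is $b_{ay_0}+\psi$, with the same $\psi$.

We apply \eqref{eq:slope} to the pairs $(p_i,\eta_i)$, $(m_i,\eta_i)$, $(m_i,a\zeta_i)$ and $(ap_i,a\zeta_i)$. The last pair is at angular distance $\pi/2-\theta_i$. We get
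\begin{align*}
e(y_0,\gamma)+\psi^+&\le0, & e(y,\gamma)+\phi^+&\le0,\\
e(y,\gamma')-\phi^-&\le0, & e(ay_0,\gamma')-\psi^-&\le-\tau .
\end{align*}
As $\psi^+\geq0$, the first inequality gives $e(y_0,\gamma)=-v$.

Suppose that $y\neq y_0$ or that $v=0$. Then $e(y,\gamma)=v$ by \eqref{eq:e}. Adding the second and third inequalities gives $v\le-e(y,\gamma')\le\tau$, and so $\tau=1$. Adding all four gives
\[e(y,\gamma')+e(ay_0,\gamma')\le-1.\]
By \eqref{eq:e}, $\gamma'$ ends at both $y$ and $ay_0$, so $y=ay_0$.

This proves that $y\in\{y_0,ay_0\}$. If $\lambda=0$, then $\tau=0$, so our supposition fails and $y=y_0$. If $\lambda=\infty$, then $v=0$, so it holds and $y=ay_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose that there is no gap. Then \eqref{star} holds, and $r=\pi$ by Proposition \ref{prop:small}. So the assumptions of this section are satisfied.

Let $\delta$ be a metric inducing the cone topology on $\bd X$. By Lemma \ref{lem:nofixed} and compactness, there is $\delta_0>0$ such that $\delta(w,aw)>\delta_0$ for all $w\in\Omega$. Consider the condition
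\begin{equation}\label{eq:apart}
\delta(a^nm_i,a^np_i)>\delta_0 .
\end{equation}

For large $i$, it fails at $n=0$, by the case $\lambda=0$ of Lemma \ref{lem:two}. For large $i$, it also holds for some $n>0$. Indeed, otherwise we could use Lemma \ref{lem:slow}(i) to choose $n_i$ with $\theta_iR_i(n_i)\to\infty$ along a subsequence, and the case $\lambda=\infty$ would give $\delta(ay_0,y_0)\le\delta_0$.

Let $n_i\geq1$ be the least $n$ satisfying \eqref{eq:apart}, and apply Lemma \ref{lem:two} along a subsequence. We have $\delta(y,y_0)\geq\delta_0$, so $y=ay_0$. By minimality of $n_i$ we have $\delta(a^{-1}y,a^{-1}y_0)\le\delta_0$. Thus $w=a^{-1}y_0\in\Omega$ satisfies $\delta(aw,w)\le\delta_0$, a contradiction.
\end{proof}

\section{Elementary actions}

It remains to deal with amenable subgroups, and with subgroups fixing a point at infinity.

\begin{proof}[Proof of Theorem \ref{thm:tits}]
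By Adams and Ballmann \cite{AB}, an amenable subgroup of a group acting geometrically on a proper $\cat(0)$ space is virtually $\Z^k$ for some $k$. In our case $k\le2$, by the flat torus theorem \cite[II.7.1]{BH}.

A non-amenable subgroup contains a non-amenable subgroup $G$ generated by a finite set $S$. If $G$ fixes no point of $\bd X$, then it contains a non-abelian free group by Theorems \ref{thm:gap} and \ref{thm:pingpong}.

Suppose that $G$ fixes $\xi\in\bd X$. For large $R$, the set $C(S,R)$ contains the ray from $o$ to $\xi$. By Section \ref{sec:axes}, the centralizer of $G$ acts geometrically on this unbounded $\cat(0)$ space. An infinite $\cat(0)$ group has an element of infinite order \cite{Sw}, so $G$ centralizes a hyperbolic element $z\in\Gamma$.

Let $H$ be the centralizer of $z$ in $\Gamma$. It acts geometrically on $\Min(z)=\R\times Y_0$, so $H/\langle z\rangle$ acts geometrically on $Y_0$; compare \cite{Ru}. As $X$ has no $3$-flat, $Y_0$ has no flat plane. Hence $H/\langle z\rangle$ is a hyperbolic group \cite[III.H.1.5]{BH}. The image of $G$ in it is non-amenable, so it contains a non-abelian free group. This free group lifts to $G$.
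\end{proof}

Corollary \ref{cor} follows, since a $2$-dimensional space contains no copy of $\R^3$.

\begin{thebibliography}{HIJKW}

\bibitem[AB]{AB} S. Adams and W. Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998).

\bibitem[BBr]{BBr} W. Ballmann and M. Brin, \emph{Orbihedra of nonpositive curvature}, Publ. Math. IH\'ES 82 (1995).

\bibitem[BBu]{BBu} W. Ballmann and S. Buyalo, \emph{Periodic rank one geodesics in Hadamard spaces}, Contemp. Math. 469 (2008).

\bibitem[BE]{BE} W. Ballmann and P. Eberlein, \emph{Fundamental groups of manifolds of nonpositive curvature}, J. Differential Geom. 25 (1987).

\bibitem[Be]{Be} M. Bestvina, \emph{Questions in geometric group theory}, problem list.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CM]{CM} P.-E. Caprace and N. Monod, \emph{Isometry groups of non-positively curved spaces: structure theory}, J. Topol. 2 (2009).

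\bibitem[GS]{GS} D. Guralnik and E. Swenson, \emph{A `transversal' for minimal invariant sets in the boundary of a CAT(0) group}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[HIJKW]{HIJKW} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, \emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

\bibitem[HK]{HK} G. C. Hruska and B. Kleiner, \emph{Hadamard spaces with isolated flats}, Geom. Topol. 9 (2005).

\bibitem[KM]{KM} A. Karlsson and G. Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. 208 (1999).

\bibitem[Kl]{Kl} B. Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).

\bibitem[LLS]{LLS} C. Le Bars, J. L\'ecureux and J. Schillewaert, \emph{A Tits alternative for $\R$-buildings of type $\tilde A_2$}, arXiv preprint, 2024.

\bibitem[OP]{OP} D. Osajda and P. Przytycki, \emph{Tits alternative for 2-dimensional CAT(0) complexes}, Forum Math. Pi 10 (2022).

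\bibitem[PS]{PS} P. Papasoglu and E. Swenson, \emph{Boundaries and JSJ decompositions of CAT(0)-groups}, Geom. Funct. Anal. 19 (2009).

\bibitem[Ri]{Ri} R. Ricks, \emph{A rank rigidity result for CAT(0) spaces with one-dimensional Tits boundaries}, arXiv:1806.00147.

\bibitem[Ru]{Ru} K. Ruane, \emph{Dynamics of the action of a CAT(0) group on the boundary}, Geom. Dedicata 84 (2001).

\bibitem[SW]{SW} M. Sageev and D. Wise, \emph{The Tits alternative for CAT(0) cubical complexes}, Bull. London Math. Soc. 37 (2005).

\bibitem[St1]{St1} S. Stadler, \emph{CAT(0) spaces of higher rank I}, Geom. Funct. Anal. 34 (2024).

\bibitem[St2]{St2} S. Stadler, \emph{Rank rigidity for CAT(0) spaces without 3-flats}, preprint.

\bibitem[Sw]{Sw} E. Swenson, \emph{A cut point theorem for CAT(0) groups}, J. Differential Geom. 53 (1999).

\bibitem[Ti]{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

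\bibitem[Xi]{Xi} X. Xie, \emph{Tits alternative for closed real analytic 4-manifolds of nonpositive curvature}, Topology Appl. 136 (2004).

\end{thebibliography}

\end{document}
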